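\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\cExt}{\mathcal{E}xt}
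\DeclareMathOperator{\lct}{lct}
\newcommand{\mlct}{\widehat{\lct}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Hodge theory and log canonical thresholds]{Hodge theory and log canonical thresholds on singular complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth variety, restricting an ideal to a smooth subvariety cannot increase its log canonical threshold. We prove that this remains true on every local complete intersection with $k$-Du Bois singularities, for all subvarieties of dimension at most $k$, including those inside the singular locus. The corresponding bound on the minimal exponent is optimal. It follows that the inequalities of Skoda and of de Fernex--Ein--Musta\c{t}\u{a} hold in this range with the same constants as on affine space. On a projective complete intersection whose cone is $k$-Du Bois, a boundary of degree $q\leq k$ is log canonical everywhere once it is so in codimension $q-1$. This determines Tian's $\alpha$-invariant of these Fano varieties, and its analogues in codimension up to $k$.
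\end{abstract}

\maketitle

\section{Introduction}

This article shows that the minimal exponent of a complete intersection controls the singularities of all divisors and ideals on it.

The motivation comes from moduli. Park \cite{Park} proved that a hypersurface $X\subset\PP^{N-1}$ of degree $d$ is GIT semistable if its minimal exponent satisfies $\me(X)\geq N/d$. Kim \cite{Kim} studied the borderline examples
$$X_{l,d}=\{x_{11}\cdots x_{1d}+\ldots+x_{l1}\cdots x_{ld}=0\}\subset\PP^{ld-1}$$
and proved that they are $K$-polystable for $l\geq 2$. GIT only tests valuations that are monomial in linear coordinates, whereas the $\alpha$- and $\delta$-invariants test all valuations. Kim bridges this difference with the large automorphism group of $X_{l,d}$. Without symmetry, controlling all valuations is difficult even for smooth complete intersections; see \cite{XZ,CDG,LiuXu} for the conjectures and for recent progress.

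The basic tool for bounding log canonical thresholds from below is the restriction theorem \cite[\S9.5]{Laz}: if $Z\subset X$ are smooth, then $\lct_x(X;\fa)\geq\lct_x(Z;\fa\cO_Z)$. It fails on singular $X$. On the surface $\{uw=t^2\}$ the function $u$ has threshold $1/2$, although it is a coordinate on the line $\{w=t=0\}$. Our main result says that a Hodge-theoretic condition restores it.

Recall that $X$ is \emph{$k$-Du Bois} if the natural maps $\Omega_X^p\to\DB_X^p$ to the graded pieces of the Du Bois complex are isomorphisms for $p\leq k$ \cite{JKSY,MOPW}. For a local complete intersection of codimension $c$ in a smooth variety, this is equivalent to $\me(X)\geq c+k$ \cite{MP,CDMO}. We write $\mlct$ for the Mather log canonical threshold (\S\ref{sec:mather}). It is defined on every variety and equals $\lct$ on a smooth one.

\begin{theo}\label{theo:main}
Let $X$ be a local complete intersection variety with $k$-Du Bois singularities, where $k\geq1$. Let $Z\subset X$ be any subvariety of positive dimension, $x\in Z$ a closed point, and $\fa\subset\fm_x$ an ideal with $\fa\cO_Z\neq0$. Then
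$$\lct_x(X;\fa)\ \geq\ \min\Big\{1,\frac{k}{\dim Z}\Big\}\cdot\mlct_x(Z;\fa\cO_Z).$$
In particular, $\lct_x(X;\fa)\geq\lct_x(Z;\fa\cO_Z)$ whenever $Z$ is smooth of dimension at most $k$.
\end{theo}

No transversality is required of $Z$, which may lie in the singular locus of $X$. There is also no correction by the multiplicity or the Jacobian ideal of $X$.

For the local consequences we use the asymptotic order $\overline{\ord}_x(g)=\lim_j\ord_{\fm_x}(g^j)/j$, the Hilbert--Samuel multiplicity $e(\cdot)$, and the log discrepancy $A_X$. A bar over an ideal denotes integral closure.

\begin{coro}\label{coro:local}
Let $X$ be as in Theorem \ref{theo:main}, of dimension $n$, and let $x\in X$ be a singular point.
\begin{enumerate}
\item For every nonzero $g\in\fm_x$ and every divisorial valuation $v$ whose center contains $x$,
$$v(g)\leq A_X(v)\cdot\overline{\ord}_x(g).$$
Hence $\fp^{(hj)}\subset\overline{\fm_x^{\,j}}$ for every prime $\fp\subset\cO_{X,x}$ of height $h\geq1$ and every $j\geq1$.
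\item If $Z\ni x$ has dimension $1\leq z\leq k$ and $\fa\cO_Z$ is primary to $\fm_x\cO_Z$, then
$$\lct_x(X;\fa)^z\cdot e(\fa\cO_{Z,x})\geq z^z.$$
\item The Jacobian ideal satisfies $\lct_x(X;\Jac_X)\geq k/(n-k)$, and the normalized volume satisfies $\widehat{\vol}(x,X)\geq k^n$.
\end{enumerate}
\end{coro}

At a smooth point, (1) is Skoda's inequality \cite{Skoda}. On a klt singularity, Li \cite{Li} proved it up to a constant depending on the singularity. The corollary says that this constant is $1$ for all $1$-Du Bois local complete intersections.

The global consequence reduces log canonicity to a condition in small codimension.

\begin{theo}\label{theo:global}
Let $X\subset\PP^{N-1}$ be a complete intersection of hypersurfaces of degree at least two, with hyperplane class $H$. Suppose that its affine cone is $k$-Du Bois, and let $1\leq q\leq k$ be an integer. Let $\Delta\sim_{\QQ}\gamma H$ be an effective $\QQ$-divisor with $\gamma\leq q$. If $(X,\Delta)$ is log canonical outside a closed subset of codimension at least $q$, then $(X,\Delta)$ is log canonical.
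\end{theo}

For projective space this is a form of a theorem of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}. Bounds for thresholds on smooth hypersurfaces go back to Pukhlikov's method of generic projections \cite{Cheltsov,dFEM}. We use a different method, which allows singularities and arbitrary codimension.

In the setting of Theorem \ref{theo:global}, $X$ is a klt Fano variety. We write $-K_X\sim rH$. Following Zhu \cite{Zhu}, let $\alpha^{(q)}(X)$ be the infimum of $m\cdot\lct(X;\cM)$ over all $m\geq 1$ and all linear systems $\cM\subset|-mK_X|$ whose base locus has codimension at least $q$. Thus $\alpha^{(1)}$ is Tian's $\alpha$-invariant.

\begin{coro}\label{coro:alpha}
Let $X$ be as in Theorem \ref{theo:global} and let $1\leq q\leq k$.
\begin{enumerate}
\item If $D_i\in|m_iH|$ and $D_1\cap\ldots\cap D_q$ has codimension $q$, then $(X,\sum_i\frac1{m_i}D_i)$ is log canonical.
\item If the base locus of $\cM\subset|mH|$ has codimension at least $q$, then $\lct(X;\cM)\geq q/m$.
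\item We have $\alpha^{(q)}(X)=q/r$.
\end{enumerate}
\end{coro}

\begin{rema}
The cone over a hypersurface $X$ of degree $d$ has minimal exponent $\min\{\me(X),N/d\}$ \cite[Theorem 6.1]{Park}. So the last two results apply, with $k=\lfloor N/d\rfloor-1$, to every hypersurface that satisfies Park's semistability criterion and has $N\geq2d$. By \cite{CDMcone}, they also apply to every smooth Fano complete intersection with largest degree $d\leq r$, with $k=\lfloor r/d\rfloor$.
\end{rema}

\begin{exam}[Sharpness]\label{exam:sharp}
Case 1. The bound on the minimal exponent cannot be lowered by any positive amount. Let $h(t)$ be a general form of degree $M+1$ in $M\geq3$ variables, and put
$$X=\{u_1w_1+\ldots+u_kw_k+h(t)=0\}.$$
By the Thom--Sebastiani formula \cite{Saito}, $\me(X)=k+1-\frac1{M+1}$. The ideal $\fa=(u_1,\ldots,u_k)$ has threshold $k$ on the $k$-plane $Z=\{w=t=0\}$. On $\{w_1\neq0\}$, the functions $u_2,\ldots,u_k$, $t$, $w$ are coordinates on $X$. Give them the weights $M+1$, $1$, $0$, respectively. The resulting valuation has $A_X(v)=k(M+1)-1$ and $v(\fa)=M+1$, and its center contains the origin. Thus $\lct_0(X;\fa)<k$.

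Case 2. Let $l,d\geq2$. The cone $C$ over $X_{l,d}$ has minimal exponent $l$, so we may take $k=l-1$. The ideal $\fa=(x_{11},\ldots,x_{l1})$ has threshold $l$ on the $l$-plane $Z=\{x_{ij}=0:j\geq2\}\subset C$. Its zero locus has codimension $l-1$ in $C$ and meets the smooth locus, so $\lct_0(C;\fa)\leq l-1$. Hence equality holds in Theorem \ref{theo:main}, with $\dim Z=k+1$.
\end{exam}

The proof rests on a statement about Jacobians. On a smooth variety, the minors of the Jacobian matrix of $g_1,\ldots,g_p$ lie in a suitable multiplier ideal; see \cite[\S4]{ELSV}. On a singular $X$ the minors depend on how one writes $dg_1\wedge\ldots\wedge dg_p$ in ambient coordinates. We show that for $p\leq k$ there is a way to write it for which the same estimate holds. For this we use the Koszul resolution of $\Omega_X^p$, whose role in the study of higher Du Bois singularities comes from \cite{MOPW,MP}. We then apply the estimate to the valuation ideals of a Koll\'ar component.

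These results do not prove the $K$-semistability of $X$. In particular they do not settle the conjecture on smooth complete intersections in \cite{CDG}. They also use only the integer part of the minimal exponent, and Example \ref{exam:sharp} suggests a refinement.

\begin{ques}
For a local complete intersection of codimension $c$ with rational singularities, does Theorem \ref{theo:main} hold with the rational number $\me(X)-c$ in place of $k$?
\end{ques}

\noindent\textbf{Organization of the paper.} Background is in \S2. The statement on Jacobians is proved in \S3. Theorem \ref{theo:main} and Corollary \ref{coro:local} are proved in \S4, and Theorem \ref{theo:global} and Corollary \ref{coro:alpha} in \S5.

\section{Preliminaries}

Varieties are integral and defined over $\CC$.

\subsection{Du Bois complexes}
We need two properties of the complexes $\DB_X^p$.

First, let $T\subset X$ be a proper closed subset containing the singular locus. Let $\pi\colon X'\to X$ be a projective resolution that is an isomorphism over $X\setminus T$, such that $E=\pi^{-1}(T)_{\mathrm{red}}$ has simple normal crossings. By \cite{Steenbrink} there is an exact triangle
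\begin{equation}\label{eqn:triangle}
R\pi_*\Omega^p_{X'}(\log E)(-E)\longrightarrow\DB_X^p\longrightarrow\DB_T^p\xrightarrow{\ +1\ }.
\end{equation}
Its first map is the identity over $X\setminus T$.

Second, for every reduced scheme $S$ of finite type,
\begin{equation}\label{eqn:support}
\dim\Supp\cH^b(\DB_S^0)\leq\dim S-b.
\end{equation}
Indeed, $\DB_S^0$ is computed by a hyperresolution $\epsilon_j\colon S_j\to S$ with $\dim S_j\leq\dim S-j$ \cite{GNPP}, and the support of $R^i\epsilon_{j*}\cO_{S_j}$ has dimension at most $\dim S_j-i$.

\subsection{Complete intersections}\label{sec:lci}
Let $X$ be a $k$-Du Bois local complete intersection with $k\geq1$, and let $S$ be its singular locus. Then
\begin{equation}\label{eqn:codim}
\codim_XS\geq2k+1
\end{equation}
by \cite{MP}, and $X$ has rational singularities by \cite{CDM}. Since $X$ is Gorenstein, it is klt.

In local arguments we shrink $X$ so that it is defined by a regular sequence in a smooth affine variety $Y$ with \'etale coordinates $x_1,\ldots,x_N$. Let $I$ be its ideal. For $p\leq k$, consider the Koszul complex
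\begin{equation}\label{eqn:koszul}
K^\bullet=\big[K^{-p}\to\cdots\to K^0\big],\qquad K^{-i}=\mathrm{Sym}^i(I/I^2)\otimes\Omega_Y^{p-i}|_X.
\end{equation}
Its terms are free, $\cH^0(K^\bullet)=\Omega_X^p$, and it has no other cohomology outside $S$. Since $X$ is Cohen--Macaulay and $\codim_XS>p$, the acyclicity lemma shows that $K^\bullet$ is a resolution of $\Omega_X^p$. By the Auslander--Buchsbaum formula, $\Omega_X^p$ has positive depth at every point of $S$. Hence it is torsion-free.

\subsection{Thresholds and Mather weights}\label{sec:mather}
For a klt variety $X$ and a nonzero ideal $\fa\subset\fm_x$, the threshold $\lct_x(X;\fa)$ is the infimum of $A_X(v)/v(\fa)$ over divisorial valuations whose center contains $x$. The infimum is unchanged if we only allow valuations with center $x$. Therefore
\begin{equation}\label{eqn:approx}
\lct_x(X;\fa)=\lim_{j\to\infty}\lct_x(X;\fa+\fm_x^j).
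\end{equation}

Now let $Z$ be any variety of dimension $z$, and let $w=\ord_F$ for a prime divisor $F$ over $Z$. Write $\cO_w$ for the valuation ring and $t$ for a uniformizer. Consider the two lattices
$$M_w\subset L_w\subset\Omega_{\CC(Z)/\CC}.$$
Here $L_w$ is the module of $1$-forms with logarithmic poles along $F$, and $M_w$ is the image of $\Omega_Z\otimes\cO_w$. There is a basis $e_1,\ldots,e_z$ of $L_w$ such that $t^{u_1}e_1,\ldots,t^{u_z}e_z$ is a basis of $M_w$, where
$$u_1(w)\geq\ldots\geq u_z(w)\geq0.$$
We call these integers the \emph{Mather weights} of $w$. Their sum is the Mather log discrepancy $\hA_Z(w)$ \cite{dFEI}. We put
$$\mlct_x(Z;\fa)=\inf_w\frac{\hA_Z(w)}{w(\fa)},$$
where $w$ runs over divisorial valuations whose center contains $x$. If $Z$ is a normal local complete intersection, then $\hA_Z(w)=A_Z(w)+w(\Jac_Z)$.

\begin{lemm}\label{lemm:weights}
Let $1\leq p\leq z$ and let $a$ be a real number. Suppose that $\bigwedge^pL_w$ is generated by elements of the form $\sum_Jh_J\omega_J$, with $\omega_J\in\bigwedge^pM_w$ and $w(h_J)\geq-a$. Then
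$$\frac pz\,\hA_Z(w)\leq u_1(w)+\ldots+u_p(w)\leq a.$$
\end{lemm}

\begin{proof}
The first inequality holds because the weights are decreasing. For the second, the coefficient of $e_1\wedge\ldots\wedge e_p$ in each generator has valuation at least $u_1+\ldots+u_p-a$. For some generator this coefficient is a unit.
\end{proof}

\subsection{Results from birational geometry}
We use the following three results.

\begin{theo}[{\cite[Theorem 6.3]{Fujino}}]\label{theo:torsion}
Let $X'$ be smooth, and let $B$ be a $\QQ$-divisor with simple normal crossing support and coefficients in $[0,1]$. Let $\pi\colon X'\to X$ be projective, and let $L\sim_{\QQ}K_{X'}+B$ be a Cartier divisor. Then every associated point of $R^i\pi_*\cO_{X'}(L)$ is the generic point of the image of $X'$ or of a stratum of $\lfloor B\rfloor$.
\end{theo}

\begin{prop}[{\cite[Proposition 2.10]{LX}}]\label{prop:kollar}
Let $x\in X$ be klt and let $\fa$ be $\fm_x$-primary. Then $\lct_x(X;\fa)$ is computed by a Koll\'ar component. In particular, it is computed by $v=\ord_F$, where $F=\mu^{-1}(x)$ for a projective birational morphism $\mu$ from a normal variety, and $-F$ is $\QQ$-Cartier and $\mu$-ample.
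\end{prop}

For such $v$, the ideals $\fa_\lambda(v)=\{g:v(g)\geq\lambda\}$ form a finitely generated graded algebra. So there is $m\geq1$ with
\begin{equation}\label{eqn:fg}
\fa_{mj}(v)=\fa_m(v)^j\qquad\text{for all }j\geq0.
\end{equation}

\begin{theo}[\cite{dFM}]\label{theo:dFM}
Let $Z$ be any variety of dimension $z$ and let $\fa$ be an $\fm_x$-primary ideal on $Z$. Then $\mlct_x(Z;\fa)^z\cdot e(\fa)\geq z^z$.
\end{theo}

\section{Lifting Jacobians}

Throughout this section $X\subset Y$ is affine and $k$-Du Bois, as in \S\ref{sec:lci}. For $J=\{j_1<\ldots<j_p\}$ we write $dx_J=dx_{j_1}\wedge\ldots\wedge dx_{j_p}$.

\begin{prop}\label{prop:lift}
Let $1\leq p\leq k$ and let $g_1,\ldots,g_p\in\cO(X)$ be nonzero. There are $\eta_J\in\cO(X)$ such that
\begin{equation}\label{eqn:identity}
dg_1\wedge\ldots\wedge dg_p=\sum_{|J|=p}\eta_J\,dx_J\qquad\text{in }\Omega_X^p,
\end{equation}
and such that every divisorial valuation $v$ over $X$ satisfies
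\begin{equation}\label{eqn:estimate}
v(\eta_J)\geq v(g_1)+\ldots+v(g_p)-A_X(v).
\end{equation}
\end{prop}

Let $D$ be the divisor of $g_1\cdots g_p$. Choose $\pi\colon X'\to X$ and $E$ as in \eqref{eqn:triangle} for $T=S\cup\Supp D$, and put
$$\cB=R\pi_*\cO_{X'}(-E).$$
Since $X$ is Gorenstein, Grothendieck duality gives
\begin{equation}\label{eqn:duality}
\cExt^i(\cB,\cO_X)\simeq R^i\pi_*\cO_{X'}(K_{X'/X}+E).
\end{equation}
We begin with a vanishing statement.

\begin{lemm}\label{lemm:vanishing}
The sheaves \eqref{eqn:duality} vanish for $1\leq i\leq k$.
\end{lemm}

\begin{proof}
We first work on $U=X\setminus\Supp D$. Since $X$ is Du Bois, \eqref{eqn:triangle} restricts to a triangle $\cB\to\cO_X\to\DB_S^0$ on $U$. Therefore
$$\cExt^i(\cB,\cO_X)|_U\simeq\cExt^{i+1}(\DB_S^0,\cO_X)|_U\qquad\text{for }i\geq1.$$
By \eqref{eqn:support} and \eqref{eqn:codim}, the support of $\cH^b(\DB_S^0)$ has codimension at least $2k+1+b$ in $X$. As $X$ is Cohen--Macaulay, $\cExt^a(\cH^b(\DB_S^0),\cO_X)=0$ whenever $a-b\leq2k$. The hyperext spectral sequence gives $\cExt^j(\DB_S^0,\cO_X)=0$ for $j\leq2k$. Since $i+1\leq k+1\leq2k$, the lemma holds on $U$.

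Now take $B=E-\epsilon\pi^*D$ for a small rational $\epsilon>0$. As $D$ is principal, $K_{X'}+E\sim_{\QQ}K_{X'}+B$. The divisor $\lfloor B\rfloor$ consists of the components of $E$ that do not appear in $\pi^*D$. Because $E$ has simple normal crossings, no stratum of $\lfloor B\rfloor$ lies in $\Supp\pi^*D$. By Theorem \ref{theo:torsion}, all associated points of the sheaves \eqref{eqn:duality} lie in $U$. So they vanish on $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
The form $\theta=\dlog g_1\wedge\ldots\wedge\dlog g_p$ is a global section of $\Omega^p_{X'}(\log E)$. Multiplication by $\theta$, the triangle \eqref{eqn:triangle} and the $k$-Du Bois condition give a morphism in the derived category
$$\phi\colon\cB\xrightarrow{\ \theta\ }R\pi_*\Omega_{X'}^p(\log E)(-E)\longrightarrow\DB_X^p\simeq\Omega_X^p\simeq K^\bullet.$$
Over $X\setminus T$ it is the map $\cO_X\to\Omega_X^p$ that sends $1$ to $\theta$.

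Consider the triangle $K^0\to K^\bullet\to K^{<0}$ of stupid truncations. The complex $K^{<0}$ is an iterated extension of the $K^{-i}[i]$ for $1\leq i\leq p$. Since $X$ is affine and $K^{-i}$ is free, Lemma \ref{lemm:vanishing} gives $\Ext^i(\cB,K^{-i})=0$ for these $i$. Hence $\Hom(\cB,K^{<0})=0$, and $\phi$ lifts to
$$\cB\longrightarrow K^0=\bigoplus_{|J|=p}\cO_X\,dx_J.$$
By \eqref{eqn:duality}, the components of the lift are rational functions
$$h_J\in H^0(X',\cO_{X'}(K_{X'/X}+E)).$$
They satisfy $\theta=\sum_Jh_J\,dx_J$ on $X\setminus T$. Since $(X',E)$ is log canonical, every divisorial valuation $v$ over $X$ satisfies
$$v(h_J)\geq-v(K_{X'/X})-v(E)\geq-v(K_{X'/X})-A_{X'}(v)=-A_X(v).$$

Put $\eta_J=g_1\cdots g_p\,h_J$. Then \eqref{eqn:estimate} holds. On $X$, the function $h_J$ has at most simple poles along the components of $D$ and no other poles in codimension one. As $X$ is normal, $\eta_J$ is regular. Finally, \eqref{eqn:identity} holds on $X\setminus T$, and hence on $X$ because $\Omega_X^p$ is torsion-free.
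\end{proof}

\begin{coro}\label{coro:mather}
Let $n=\dim X$ and suppose that $k\leq n$. For every $v=\ord_F$ over $X$,
$$\frac kn\,\hA_X(v)\leq u_1(v)+\ldots+u_k(v)\leq A_X(v).$$
\end{coro}

\begin{proof}
The module $L_v$ is generated by the logarithmic differentials of nonzero rational functions, hence by those of nonzero elements of $\cO(X)$. Divide \eqref{eqn:identity}, for $p=k$, by $g_1\cdots g_k$. By \eqref{eqn:estimate}, Lemma \ref{lemm:weights} applies with $a=A_X(v)$.
\end{proof}

\section{The restriction theorem}

\subsection{Transfer to a subvariety}
Since \eqref{eqn:identity} is an identity of K\"ahler forms, it restricts to every subvariety $Z$. The estimate \eqref{eqn:estimate} concerns valuations on $X$, and we use finite generation to transfer it to $Z$.

Recall that the \emph{Rees valuations} of a nonzero ideal are the valuations $\ord_F$, where $F$ is a component of the divisor that the ideal defines on its normalized blow-up.

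\begin{prop}\label{prop:transfer}
Let $X$ be as in \S3. Let $v$ be the valuation of a prime divisor with center $x$, and suppose that it satisfies \eqref{eqn:fg}. Put $\fb=\fa_m(v)$. Let $Z\ni x$ be a subvariety of dimension $z\geq1$, and put $p=\min\{k,z\}$. Then every Rees valuation $w$ of $\fb\cO_Z$ has center $x$. With $\kappa=w(\fb\cO_Z)/m>0$, it satisfies
$$w(g|_Z)\geq\kappa\,v(g)\quad\text{for all }g\in\cO(X),\qquad\text{and}\qquad\frac pz\,\hA_Z(w)\leq\kappa\,A_X(v).$$
\end{prop}

\begin{proof}
The ideal $\fb$ is $\fm_x$-primary, so $w$ has center $x$. For $g\neq0$, \eqref{eqn:fg} gives $g^m\in\fb^{v(g)}$. This proves the first inequality.

Write $w=\ord_F$, with $F$ on the normalized blow-up of $\fb\cO_Z$. Generators $b_0,\ldots,b_s$ of $\fb$ define a finite morphism from this normalized blow-up to $Z\times\PP^s$. Since $F$ lies over $x$, its image in $\PP^s$ has dimension $z-1$. So we can choose $g_1,\ldots,g_z$ among the generators such that
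$$w(g_1|_Z)=\ldots=w(g_z|_Z)=\kappa m$$
and the residues of $g_2/g_1,\ldots,g_z/g_1$ form a transcendence basis of $\CC(F)$.

The forms $\dlog(g_i/g_1)$ for $i\geq2$ are regular at the generic point of $F$, and they restrict to a basis of $\Omega_{\CC(F)/\CC}$. The form $\dlog g_1$ has residue $\kappa m\neq0$ along $F$. Hence $\dlog g_1|_Z,\ldots,\dlog g_z|_Z$ is a basis of $L_w$.

Let $P\subset\{1,\ldots,z\}$ have $p$ elements. Apply Proposition \ref{prop:lift} to $(g_i)_{i\in P}$. Since $v(g_i)\geq m$, the resulting coefficients satisfy $v(\eta_J)\geq pm-A_X(v)$. The first inequality then gives
$$w(\eta_J|_Z)\geq\kappa pm-\kappa A_X(v).$$
Restrict \eqref{eqn:identity} to $Z$ and divide by $\prod_{i\in P}g_i|_Z$, whose valuation is exactly $\kappa pm$. We obtain
$$\bigwedge_{i\in P}\dlog g_i|_Z=\sum_Jh_J\,dx_J|_Z,\qquad w(h_J)\geq-\kappa A_X(v).$$
As $P$ varies, the left sides generate $\bigwedge^pL_w$. Lemma \ref{lemm:weights} gives the second inequality.
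\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We may shrink $X$ around $x$ as in \S\ref{sec:lci}. Keep the notation $z$ and $p$ above, and fix $j\geq1$. By Proposition \ref{prop:kollar}, the threshold of $\fa+\fm_x^j$ is computed by a valuation $v$ with center $x$ that satisfies \eqref{eqn:fg}. Choose $w$ as in Proposition \ref{prop:transfer}. Then $w(\fa\cO_Z)\geq\kappa\,v(\fa)\geq\kappa\,v(\fa+\fm_x^j)$, so
\begin{equation}\label{eqn:strong}
\lct_x(X;\fa+\fm_x^j)=\frac{A_X(v)}{v(\fa+\fm_x^j)}\geq\frac pz\cdot\frac{\hA_Z(w)}{w(\fa\cO_Z)}.
\end{equation}
The right side is at least $\frac pz\,\mlct_x(Z;\fa\cO_Z)$. We conclude by \eqref{eqn:approx}.
\end{proof}

\subsection{Local consequences}

\begin{proof}[Proof of Corollary \ref{coro:local}]
(1) Let $Z$ be a curve through $x$ on which $g$ is not identically zero, and let $w$ be the valuation of a branch of $Z$ at $x$. Then $w$ is a Rees valuation of every $\fm_x$-primary ideal on $Z$, and $\hA_Z(w)=w(\fm_x\cO_Z)$. So we may use this same $w$ in \eqref{eqn:strong} for all $j$, and we get
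$$\lct_x(X;g)\geq\frac{w(\fm_x\cO_Z)}{w(g|_Z)}.$$
By Rees's theorem, $\overline{\ord}_x(g)=\ord_F(g)/\ord_F(\fm_x)$ for some Rees valuation $\ord_F$ of $\fm_x$. Take a curve meeting $F$ transversally at a general point. Let $Z$ be its image in $X$ and $w$ the corresponding branch. The right side above is then $1/\overline{\ord}_x(g)$. This is the asserted inequality.

Now let $\fp$ have height $h$. The maximal ideal of $\cO_{X,\fp}$ has a reduction generated by $h$ elements, so its log canonical threshold is at most $h$. Choose a divisorial valuation $v$ with center $\fp$ and $A_X(v)\leq h\,v(\fp)$. A nonzero $g\in\fp^{(hj)}$ has $v(g)\geq jA_X(v)$. Hence $\overline{\ord}_x(g)\geq j$, which means $g\in\overline{\fm_x^{\,j}}$.

(2) Combine Theorems \ref{theo:main} and \ref{theo:dFM}.

(3) We have $k<n$ by \eqref{eqn:codim}. Since $\hA_X(v)=A_X(v)+v(\Jac_X)$, Corollary \ref{coro:mather} gives $k\,v(\Jac_X)\leq(n-k)A_X(v)$. For the volume, \cite{Liu} shows that $\widehat{\vol}(x,X)$ is the infimum of $\lct_x(X;\fa)^n e(\fa)$ over $\fm_x$-primary ideals. By Theorem \ref{theo:main} with $Z=X$ and Theorem \ref{theo:dFM}, each of these numbers is at least $(k/n)^nn^n=k^n$.
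\end{proof}

\section{Projective complete intersections}

Let $X\subset\PP^{N-1}$ be as in Theorem \ref{theo:global}. Let $C$ be its affine cone and put $n=\dim C$. The vertex is singular, so $n\geq2k+1$ by \eqref{eqn:codim}. The cone is klt, and therefore $X$ is a klt Fano variety. The idea is to apply Theorem \ref{theo:main} at the vertex, where a single general linear section sees the singularities of $\Delta$ at all points of $X$.

\begin{proof}[Proof of Theorem \ref{theo:global}]
We may assume $\Delta\neq0$. Since $C$ is normal, we can write $\Delta=\frac1s\operatorname{div}(G)$ for a homogeneous $G\in\cO(C)$ of degree $s\gamma$.

Intersect $X$ with $n-q$ general hyperplanes, and let $W$ be a connected component of the result. It has dimension $q-1$. It avoids the singular locus of $X$ and the locus where $(X,\Delta)$ is not log canonical, since both have codimension at least $q$. By Bertini's theorem, $W$ is smooth, it is not contained in $\Supp\Delta$, and $(W,\Delta|_W)$ is log canonical.

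Let $Z\subset C$ be the reduced cone over $W$, so that $\dim Z=q$. Its blow-up $Z'$ at the vertex is the total space of $\cO_W(-1)$. Let $E$ be the zero section and $\Delta'$ the pullback of $\Delta|_W$ to $Z'$. Then $(Z',E+\Delta')$ is log canonical, and
$$\tfrac1s\operatorname{div}_{Z'}(G)=\gamma E+\Delta'.$$

In a chart with $x_1=t$ and $x_i=ty_i$, we have $dx_1=t\dlog t$ and $dx_i-y_i\,dx_1=t\,dy_i$. The $dy_i$ generate $\Omega_W$. So the image of $\Omega_Z$ in $\Omega_{Z'}$ generates $\Omega_{Z'}(\log E)(-E)$, whose determinant is $\omega_{Z'}(-(q-1)E)$. Every divisorial valuation $w$ over $Z$ therefore satisfies
$$\hA_Z(w)=A_{Z'}(w)+(q-1)w(E)\geq q\,w(E)+w(\Delta')\geq\tfrac1s\,w(G|_Z).$$
Thus $\mlct_0(Z;G|_Z)\geq1/s$. Since $q\leq k$, Theorem \ref{theo:main} shows that $(C,\frac1s\operatorname{div}G)$ is log canonical near the vertex. By homogeneity it is log canonical everywhere. As $C\setminus\{0\}\to X$ is smooth and surjective, $(X,\Delta)$ is log canonical.
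\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:alpha}]
(1) We use induction on $q$, starting from the klt variety $X$ for $q=0$. Since the $D_i$ are ample and $q\leq\dim X$, any $q-1$ of them meet in codimension $q-1$. By induction, the pair is log canonical outside $D_1\cap\ldots\cap D_q$. Its boundary is $\QQ$-linearly equivalent to $qH$, so Theorem \ref{theo:global} applies.

(2) Take general members $D_1,\ldots,D_q$ of $\cM$, and suppose first that they meet in codimension $q$. By (1), every divisorial valuation satisfies
$$A_X(v)\geq\frac1m\sum_iv(D_i)\geq\frac qm\,v(\cM).$$
It remains to check the codimension. For $i<q$, no component of codimension $i$ of $D_1\cap\ldots\cap D_i$ lies in the base locus, so a general $D_{i+1}$ cuts each of them properly. The claim follows by induction on $i$.

(3) Part (2) gives $\alpha^{(q)}(X)\geq q/r$. For the reverse inequality, take general linear forms $\ell_1,\ldots,\ell_q$. The system spanned by $\ell_1^r,\ldots,\ell_q^r$ lies in $|-K_X|$ and has a base locus of codimension $q$. At a general point of that locus its threshold is $q/r$.
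\end{proof}

\end{document}
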